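\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigcor}[bigthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{GS}{Geometric setting (GS)}
\newtheorem*{KLT}{Geometric assumption (KLT)}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\CX}{\mathcal X}\newcommand{\CU}{\mathcal U}\newcommand{\CV}{\mathcal V}
\newcommand{\CE}{\mathcal E}\newcommand{\CO}{\mathcal O}\newcommand{\CA}{\mathcal A}
\newcommand{\BC}{\mathbb C}\newcommand{\BD}{\mathbb D}\newcommand{\BB}{\mathbb B}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BP}{\mathbb P}\newcommand{\BT}{\mathbb T}
\newcommand{\om}{\omega}\newcommand{\vph}{\varphi}\newcommand{\vep}{\varepsilon}
\newcommand{\ddc}{dd^c}\newcommand{\fa}{\mathfrak a}\newcommand{\olog}{\omega_{\log}}
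\newcommand{\grad}[1]{i\partial #1\wedge\bar\partial #1}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\PSH}{PSH}\DeclareMathOperator{\MA}{MA}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\supp}{supp}

\title{H\"older estimates in families of singular hermitian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that solutions of complex Monge--Amp\`ere equations with $L^p$ densities on compact hermitian varieties with log terminal singularities are H\"older continuous across the singular set, uniformly in families. We also prove the sup-$L^1$ comparison conjecture for all hermitian families with reduced irreducible fibres, which makes Pan's uniform $L^\infty$-estimate unconditional. The results apply to Chern--Ricci flat and K\"ahler--Einstein potentials.
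\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Given a family $\pi:\CX\to\BD$ of compact hermitian varieties, one wants to control solutions of Monge--Amp\`ere equations on the fibres by constants independent of the fibre. Di Nezza--Guedj--Guenancia \cite{DGG} did this in the sup norm for K\"ahler families. Pan \cite[Theorem A]{Pan} treated hermitian families, assuming a conjectural sup-$L^1$ comparison. We prove this comparison and, for log terminal fibres, replace the sup norm by a H\"older norm.

On a compact K\"ahler manifold, solutions with $L^p$ density are bounded and H\"older continuous by theorems of Ko{\l}odziej \cite{Kol98,Kol08}; see \cite{LPT} for hermitian manifolds. On singular varieties, bounded solutions were constructed by Eyssidieux--Guedj--Zeriahi \cite{EGZ} and, without the K\"ahler condition, by Guedj--Lu \cite{GL}. In the K\"ahler case they are locally H\"older on the regular locus \cite{DDGHKZ}. Continuity at the singular points is due to Cho--Choi \cite{CC}, after partial results such as \cite{GGZ}, and Dang \cite{Dang} extended it to hermitian varieties with log terminal singularities.

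Moduli of continuity at the singular points have required further assumptions. Do--Vu \cite{DV} obtained logarithmic moduli in certain projective situations. Guo--Ko{\l}odziej--Song--Sturm \cite{GKSS} proved H\"older estimates for polarized manifolds with Ricci and diameter bounds, and hence for smoothable K\"ahler--Einstein varieties. An extension under an RCD hypothesis is announced in \cite{GSS}, where the general problem is recorded as open. To our knowledge, Theorem~\ref{A} below is new even for a single projective variety.

\subsection*{Uniform H\"older estimate}
We work in the setting of \cite{Pan}.

\begin{GS}
$\CX$ is an irreducible reduced complex space of dimension $n+1$ with a hermitian metric $\om$. The holomorphic map $\pi:\CX\to\BD$ is proper and surjective, and its fibres $X_t$ are reduced and irreducible. We put $\om_t=\om|_{X_t}$.
\end{GS}

Fix $p>1$ and $c_f,C_f>0$. By a \emph{solution} we mean a pair $(\vph,c)$, with $\vph\in\PSH(X_t,\om_t)\cap L^\infty$ for some $|t|\le 1/2$ and $c>0$, such that
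\begin{equation}\tag{MA}
(\om_t+\ddc\vph)^n=cf\om_t^n,\qquad \sup_{X_t}\vph=0,
\end{equation}
for a density $f\ge0$ satisfying
\begin{equation}\tag{IB}
\int_{X_t}f^{1/n}\om_t^n\ge c_f,\qquad \|f\|_{L^p(X_t,\om_t^n)}\le C_f.
\end{equation}
We also fix a distance $d$ on $\CX$ which is locally bi-Lipschitz to the Euclidean distance of local embeddings.

\begin{KLT}
$\CX$ and all the fibres are normal. There is an effective $\BQ$-divisor $\Delta$, possibly zero and containing no fibre, such that $K_\CX+\Delta$ is $\BQ$-Cartier and every pair $(X_t,\Delta|_{X_t})$ is klt.
\end{KLT}

\begin{bigthm}\label{A}
Assume (GS) and (KLT). There are $\alpha,C>0$, depending only on the family and on $p,c_f,C_f$, such that every solution satisfies
\[
c+c^{-1}+\|\vph\|_{L^\infty}\le C\quad\text{and}\quad |\vph(x)-\vph(y)|\le C\,d(x,y)^\alpha\quad\text{for all }x,y\in X_t.
\]
\end{bigthm}

The singularities need not be isolated or smoothable, and no curvature bound is imposed. The proof is by contradiction and gives no value for $\alpha$. We do not know whether normality of the fibres would suffice. The klt condition enters through Lemma~\ref{kollar}.

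\subsection*{Sup-$L^1$ comparison conjecture}
Part (i) of the next theorem was conjectured in \cite[Conjecture 3.1]{DGG} for K\"ahler families and proved in that case by Ou \cite[Corollary 4.8]{Ou}. Its hermitian form is Conjecture (SL) of \cite{Pan}. It is proved there for locally trivial families and for smoothings of isolated singularities.

\begin{bigthm}\label{B}
Assume only (GS). There is a constant $C$ such that
\begin{enumerate}
\item $\int_{X_t}(\sup_{X_t}u-u)\,\om_t^n\le C$ for all $|t|\le1/2$ and all $u\in\PSH(X_t,\om_t)$;
\item every solution satisfies $c+c^{-1}+\|\vph\|_{L^\infty}\le C$.
\end{enumerate}
\end{bigthm}

Thus \cite[Theorem A]{Pan} holds without assuming Conjecture (SL) or local irreducibility.

\subsection*{Families of Calabi--Yau varieties}
Pan's Theorem C bounds Chern--Ricci flat potentials in smoothings of isolated canonical singularities. We obtain the following.

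\begin{bigcor}\label{C}
\begin{enumerate}
\item Assume (GS), that $\CX$ is normal, that $K_{\CX/\BD}$ is trivialized by $\Omega$, and that the fibres have canonical singularities. Then the bounded solutions of $(\om_t+\ddc\vph_t)^n=c_t\,i^{n^2}\Omega_t\wedge\overline{\Omega}_t$ with $\sup\vph_t=0$ satisfy $c_t+c_t^{-1}+\|\vph_t\|_{C^\alpha(X_t,d)}\le C$ for $|t|\le1/2$.
\item The potential of a singular K\"ahler--Einstein metric on a compact K\"ahler klt pair is H\"older continuous on the whole variety.
\end{enumerate}
\end{bigcor}

\subsection*{Structure of the article}
\begin{itemize}
\item Section 1 lists the results we quote, and Section 2 proves Theorem~\ref{B}.
\item Section 3 shows that a holomorphic function cannot concentrate in a very small set with respect to the weight $e^{-m\vph}$.
\item Section 4 assumes that Theorem~\ref{A} fails and approximates the fibres by cones near the bad points. The bases of these cones may degenerate, and Section 5 gives estimates on them that remain uniform.
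\item Section 6 constructs a concentrated holomorphic function, which contradicts Section 3.
\item Section 7 deduces Corollary~\ref{C}.
\end{itemize}
Several ideas are borrowed. Section 3 adapts Demailly's gluing of local Bergman kernels \cite{Dem92}. The cones come from Koll\'ar components \cite{Xu}. Transplanting a function from a cone and correcting it by an $L^2$ estimate follows Donaldson--Sun \cite{DS}. Finite projections are used for a related purpose in \cite{GSS}.

\section{Preliminaries}

We put $\ddc=i\partial\bar\partial$, $\MA(u)=(\om_t+\ddc u)^n$ and $\jb{x}=\sqrt{1+x^2}$. Lebesgue measure is $dV$. Psh functions on a complex space are local restrictions of ambient ones. The constants $C$ may change from line to line, but they depend neither on $t$ nor on the solution.

\subsection{Finite projections}
Embed a neighborhood of a point of $\CX$ in $\BC^N$. For a generic linear map $\varpi:\BC^N\to\BC^n$, the map $(\pi,\varpi)$ makes a smaller neighborhood $\CU$ a branched covering of the product of a disc and a ball $\BB$. We normalize $\BB$ to be the unit ball. Since the fibres are reduced, $\pi$ is a submersion along $X_t^{\rm reg}$. So we may assume that the discriminant $\operatorname{disc}(t,\cdot)$ of a generic linear form is not identically zero for any $t$ in the closed disc.

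Let $\CU'$ be the preimage of the product of the disc and ball of half the radii. In generic linear coordinates every coordinate projection is of the above kind. Hence $\pi^{-1}(\overline\BD_{1/2})$ is covered by finitely many sets $\CU_j'$ with
\begin{equation}\label{proj}
\varpi_j^*dV\le C\om_t^n\ \text{ on }X_t\cap\CU_j,\qquad \om_t^n\le C\sum_j\mathbf 1_{\CU_j'}\,\varpi_j^*dV .
\end{equation}
Fix bounded smooth functions $\rho_j\le0$ on $\CU_j$ with $\ddc\rho_j\ge\om$.

If $u$ is psh on a branched covering $\varpi$, then the sum $\varpi_*u$ and the maximum $\varpi_\vee u$ over the fibres are psh. If $u\le0$, then $u\ge(\varpi_*u)\circ\varpi$.

\subsection{Quoted results}
Besides standard pluripotential theory, resolution of singularities and the {\L}ojasiewicz inequality, we use the following.

\step{(T1) Domination principle \cite[\S1]{GL}.} If $u,v$ are bounded $\om_t$-psh functions and $2\MA(u)\le\MA(v)$ on $\{u<v\}$, then $v\le u$. This is proved for semipositive big forms on manifolds, and one applies it on a resolution.

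\step{(T2) $L^2$ estimate \cite{Dem82}.} Let $\mu$ be a Ricci flat volume form and $\Phi$ a bounded psh function on a Stein manifold. Let $\chi$ be a real test function with $\grad\chi\le H\,\ddc\Phi$, where $H\geq0$ is bounded. Then some holomorphic $F$ satisfies $\int|F-\chi|^2e^{-\Phi}d\mu\le\int He^{-\Phi}d\mu$.

\step{(T3) Variation of Bergman kernels \cite{Ber}, \cite[\S3.5]{GZ}.} Let $\mu$ be a volume form on a Stein manifold $Y$, and let $\mathcal D\subset\BC^k\times Y$ be a Stein open set. Let $\Phi$ be a locally bounded quasi-psh function on $\mathcal D$ with $\ddc\Phi+\Ric(\mu)\ge0$. Then the logarithm of the diagonal Bergman kernel of the slices of $\mathcal D$, for the measures $e^{-\Phi}\mu$, is psh on $\mathcal D$.

\step{(T4) Semicontinuity \cite[Theorem 0.2]{DK}.} If psh functions $u_k$ tend to $u$ in $L^1_{\rm loc}$ and $e^{-2u}$ is integrable near a compact set $K$, then $e^{-u_k}\to e^{-u}$ in $L^1(K)$.

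\step{(T5) Finite generation and connectedness.} Let $\rho:Y\to Z$ be a projective bimeromorphic morphism from a manifold to a normal space. Let $\Gamma$ be a $\BQ$-divisor with simple normal crossings.

(a) If its coefficients lie in $[0,1)$, then $\bigoplus_j\rho_*\CO_Y(\lfloor j(K_Y+\Gamma)\rfloor)$ is locally finitely generated \cite[Theorem 1.18]{Fuj}.

(b) If $\rho_*\Gamma\ge0$ and $-(K_Y+\Gamma)$ is $\rho$-ample, then the union of the components of coefficient $\ge1$ meets each fibre in a connected set \cite[Theorem 5.48]{KM}. The proof uses only relative Kawamata--Viehweg vanishing, which holds for analytic spaces.

\step{(T6) Toroidalization \cite[Theorem 1.1]{ADK}.} Let $\CE_0\to B_0$ be a dominant morphism of projective varieties and $Z_0\subsetneq\CE_0$ a closed subset. There are smooth projective modifications $\CE$ and $B$, with simple normal crossing boundaries, such that $\CE\to B$ is toroidal. The complement of the boundary of $\CE$ embeds as an open subset of $\CE_0\setminus Z_0$. Toroidal means locally monomial in coordinates each of which is a unit or an equation of a boundary component.

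\section{Sup-$L^1$ comparison and uniform $L^\infty$-estimate}

\begin{proof}[Proof of Theorem~\ref{B}(i)]
Suppose that $v_k\in\PSH(X_{t_k},\om_{t_k})$ satisfy $\sup v_k=0$ and $A_k=\int|v_k|\,\om_{t_k}^n\to\infty$. We may assume $t_k\to t_\infty$. Put $u_k=v_k/A_k$.

In product charts along $X_{t_\infty}^{\rm reg}$, a subsequence of $u_k$ converges in $L^1_{\rm loc}$ to a nonpositive psh function on $X_{t_\infty}^{\rm reg}$. This function extends to a resolution, which is compact and connected. So it is a constant $-a\le0$.

The psh functions $\varpi_{j\vee}(u_k+\rho_j/A_k)\le0$ converge to $-a$ off a hypersurface, hence in $L^1_{\rm loc}(\BB)$. We may assume that one set $\CU_j'$ contains a maximum point of every $u_k$. Hartogs' lemma then gives $a=0$. In the same way $\varpi_{j*}(u_k+\rho_j/A_k)\to0$ in $L^1_{\rm loc}(\BB)$ for every $j$. By \eqref{proj}, $\int|u_k|\,\om_{t_k}^n\to0$. But this integral equals $1$.
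\end{proof}

If $u\in\PSH(X_t,\om_t)$ and $\sup u=0$, the functions $\varpi_{j*}(u+\rho_j)$ are now bounded in $L^1(\BB)$. Skoda's uniform integrability theorem in $\BB$ and \eqref{proj} give $\alpha_0>0$ with
\begin{equation}\label{skoda}
\int_{X_t}e^{-\alpha_0u}\,\om_t^n\le C .
\end{equation}
The rest of this section follows the method of \cite{GL,Pan}, except that the local subsolutions are pulled back from a ball. Fix $p'\in(1,p)$.

\begin{lem}\label{sub}
There is $m_0>0$ with the following property. If $g\ge0$ and $\|g\|_{L^{p'}(X_t)}\le1$, then some $\psi\in\PSH(X_t,\om_t)$ satisfies $-1\le\psi\le0$ and $\MA(\psi)\ge m_0\,g\,\om_t^n$.
\end{lem}

\begin{proof}
By \eqref{proj}, $\varpi_{j*}g$ is bounded in $L^{p'}(\BB)$. By \cite{Kol98} there is a psh function $v_j$ on $\BB$ with $-C\le v_j\le0$ and $(\ddc v_j)^n=\varpi_{j*}g\,dV$. For a large uniform $C'$, the function $\max\{v_j-1,C'(|w|^2-\frac12)\}$ equals $v_j-1$ for $|w|\le\frac12$ and equals the quadratic for $|w|^2\ge\frac12$. Cut it off near $\partial\BB$, pull it back, and extend it by zero. This gives a uniformly bounded $C\om_t$-psh function $\psi_j$ on $X_t$. By \eqref{proj}, $\psi=\vep\sum_j\psi_j-\frac12$ works for a small uniform $\vep$.
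\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}(ii)]
As in \cite[\S2.2]{Pan}, the arithmetic-geometric mean inequality and part (i) give
\[
c^{1/n}c_f\le\int_{X_t}(\om_t+\ddc\vph)\wedge\om_t^{n-1}=\int_{X_t}\om_t^n+\int_{X_t}\vph\,\ddc\om_t^{n-1}\le C .
\]
By \eqref{skoda}, $e^{-\vep\vph}f$ is bounded in $L^{p'}$ for a small uniform $\vep$. Lemma~\ref{sub} gives $\psi$ with $\MA(\psi)\ge m_1e^{-\vep\vph}f\om_t^n$, where $m_1>0$ is uniform. Define $A$ by $m_1e^{\vep A}=2c$. On $\{\vph<\psi-A\}$ we have $\MA(\psi)\ge2\MA(\vph)$, so (T1) gives $0\ge\vph\ge-1-A$. The upper bound on $c$ therefore bounds $\vph$, and the inequality $A\ge-1$ bounds $c$ from below.
\end{proof}

\begin{lem}\label{stab}
There is $\gamma_0>0$ such that, for every solution $\vph$ and every $v\in\PSH(X_t,\om_t)$ with $|v|\le C_0$,
\[
\sup_{X_t}(v-\vph)\le C(C_0)\,\Vol(\{v>\vph\})^{\gamma_0}.
\]
\end{lem}

\begin{proof}
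Let $G=\{v>\vph\}$, and take $\vep>0$ with $m_0\vep^n\ge2\|\mathbf 1_Gcf\|_{L^{p'}}$. By H\"older's inequality it suffices to prove $v-\vph\le C\vep$. We may assume $\vep<1$. Choose $\psi$ as in Lemma~\ref{sub} with $\vep^n\MA(\psi)\ge2\cdot\mathbf 1_Gcf\om_t^n$. The function $v'=(1-\vep)v+\vep(\psi-C_0)$ is at most $v$. Hence $\MA(v')\ge2\MA(\vph)$ on $\{\vph<v'\}\subset G$, and $v'\le\vph$ by (T1).
\end{proof}

\section{Uniform weighted mean value inequality}

From now on we assume (KLT). Choose $l$ such that $l(K_{\CX/\BD}+\Delta)$ is Cartier, and fix a smooth metric on this line bundle. A local generator $\eta$ defines measures $\mu_t=|\eta\wedge\bar\eta|^{1/l}/\|\eta\|^{2/l}$ on the fibres.

On $X_t^\circ=X_t^{\rm reg}\setminus\supp\Delta$ these are smooth volume forms with $\Ric(\mu_t)\ge-C\om_t$. Moreover $\om_t^n\le C\mu_t$, because the $l$-th power of an ambient holomorphic $n$-form is a holomorphic multiple of $\eta$. By this bound and normality, holomorphic functions in $L^2(\mu_t)$ extend across hypersurfaces. We can therefore apply (T2) and (T3) on Stein open subsets of $X_t$, after removing a hypersurface that contains the complement of $X_t^\circ$.

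Let $B(y,R)$ be the $d$-ball in $X_t$, and put $\vph^R(y)=\sup_{B(y,R)}\vph$.

\begin{lem}\label{supconv}
There is $\gamma_1>0$ such that, for small $R$, every solution satisfies $\vph^R\le\vph+CR^{1/4}$ outside a set of volume at most $CR^{\gamma_1}$.
\end{lem}

\begin{proof}
By \eqref{proj} we may work in one $\CU_j'$ with the measure $\varpi_j^*dV$. The set $\{|\operatorname{disc}(t,\cdot)|<R^{1/4}\}$ has measure at most $CR^{\gamma_1}$ for some $\gamma_1\le 1/4$, uniformly in $t$. Suppose $\varpi_j(y)$ lies outside it. Then the covering is trivial over the ball of radius $R^{1/4}/C$ about $\varpi_j(y)$, and its sheets are at least $R^{1/4}/C$ apart. Cauchy's estimate shows that $B(y,R)$ lies in the sheet of $y$.

Let $u=\vph+\rho_j$, and let $\tilde u$ be its mean over balls of radius $R^{1/2}$ in each sheet. Since $u$ is bounded and psh, $u\le\tilde u$ and $\sup_{B(y,R)}u\le\tilde u(y)+CR^{1/2}$. The sum of $\tilde u-u$ over the sheets is the difference between the bounded function $\varpi_{j*}u$ averaged over balls of radius $R^{1/2}$ and $\varpi_{j*}u$ itself. Its integral over the half ball is at most $CR^{1/2}$. Chebyshev's inequality concludes.
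\end{proof}

\begin{prop}\label{BM}
There are $\gamma,R_0>0$ with the following property. Let $\vph$ be a solution, $y\in X_t^\circ$, $R\le R_0$ and $1\le m\le R^{-\gamma}$. Then every holomorphic function $F$ on $B(y,R)$ satisfies
\[
|F(y)|^2e^{-m\vph(y)}\le CR^{-2n}\int_{B(y,R)}|F|^2e^{-m\vph}\,d\mu_t .
\]
\end{prop}

\begin{proof}
Take finitely many embedding charts $\CV_i\Supset\CV_i'\Supset\CV_i''$ such that the $\CV_i''$ cover $\pi^{-1}(\overline\BD_{1/2})$. Assume $m\le R^{-1/2}$. For $y\in X_t^\circ\cap\CV_i'$ and $R'\le CR$, put
\[
K_i(y,R')=\sup\Big\{|F(y)|^2:\ \int_{X_t\cap\{|x-y|<R'\}}|F(x)|^2e^{-m\vph(x)-|x-y|^2/R^2}d\mu_t(x)\le1\Big\}.
\]
The mean value inequality on analytic sets gives
\begin{equation}\label{Kup}
K_i(y,R')\le CR'^{-2n}\exp\big(m\vph^{CR}(y)\big).
\end{equation}

\step{Step 1: Curvature.} Extend $\om$ to the ambient space. For $|x-y|\le CR$ and vectors $a,b$, we have $\om_x(a)\le(1+CR)\big[(1+\frac1m)\om_y(b)+(1+m)\om_y(a-b)\big]$. Since $m^2\le R^{-1}$, it follows for small $R$ that
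\[
(m+C)\,\om_x(a)\le R^{-2}|a-b|^2+(m+C')\,\om_y(b).
\]
Near a given point, replace $(m+C')\om_y$ by an arbitrarily close larger K\"ahler form, and add its potential, a function of $y$ alone, to the weight. Apply (T3) with parameter $y$ and restrict to the diagonal $x=y$. We find that $\log K_i(\cdot,R)$ is $(m+C')\om_t$-psh.

By (T3) again, $\log K_i(y,R')$ is convex in $\log R'$. It is nonincreasing, so \eqref{Kup} forces its slope to lie in $[-2n,0]$. The distances of two charts are comparable, and the Gaussian weights are bounded. Hence $|\log K_i(\cdot,R)-\log K_j(\cdot,R)|\le C$ on overlaps.

\step{Step 2: Gluing.} Choose smooth functions $\chi_i\le0$ that vanish on $\CV_i''$ and are sufficiently negative near $\partial\CV_i'$. Then $\Psi=\max_i(\log K_i(\cdot,R)+\chi_i)$ is $(m+C_1)\om_t$-psh on $X_t^\circ$. It is bounded above, so it extends to the normal space $X_t$. By \eqref{Kup}, for a large constant $C_2$ the $\om_t$-psh function
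\[
v=\max\Big\{\frac{\Psi+2n\log R-C_2}{m+C_1},\ -\|\vph\|_{L^\infty}\Big\}
\]
satisfies $v\le\vph^{CR}$. Lemmas~\ref{supconv} and~\ref{stab} give $v\le\vph+CR^\gamma$ everywhere, for some $\gamma\in(0,\frac14]$. If $m\le R^{-\gamma}$, this yields $\Psi\le m\vph-2n\log R+C$. That is the assertion, up to multiplying $R$ by a constant.
\end{proof}

\section{Approximation by cones}

If $n=1$, the family is smooth and Theorem~\ref{A} follows from linear elliptic estimates. Assume $n\ge2$. It suffices to find $\alpha,r_0>0$ such that $\vph^r-\vph^{r^2}\le r^\alpha$ for all solutions and all $r\le r_0$. Indeed, summing over the radii $r^{2^j}$ and using upper semicontinuity then gives $\vph^r-\vph\le Cr^\alpha$.

\emph{Until the end of Section 6 we suppose that this fails.} Then there are solutions $\vph_k$ on $X_{t_k}$, points $y_k\in X_{t_k}$ tending to some $o\in\CX$, and radii $r_k\to0$, such that
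\begin{equation}\label{fail}
\sup_{B(y_k,r_k)}\vph_k-\sup_{B(y_k,r_k^2)}\vph_k\ge r_k^{1/k}.
\end{equation}
We write $r=r_k$, $\vph=\vph_k$ and $L=\log(1/r)$. The symbol $r^{o(1)}$ denotes a positive sequence, large or small, whose logarithm is $o(L)$. Statements are meant for large $k$, and we pass to subsequences freely.

Fix an embedding in $\BC^N$ and a generator $\eta$ near $o$. We replace $\mu_{t_k}$ by the comparable Ricci flat measure $\mu=|\eta\wedge\bar\eta|^{1/l}$.

\subsection{Choice of the vertex}

\begin{lem}\label{vertex}
There are a smooth germ $(S,0)$, a holomorphic map $x:(S,0)\to(\CX,o)$, points $s_k\to0$ and $c_0\in(0,1)$ such that $|x(s_k)-y_k|\le r^{c_0}$, and such that $|\phi(s_k)|=r^{o(1)}$ for every nonzero $\phi$ in the field $\kappa$ of meromorphic germs on $(S,0)$.
\end{lem}

\begin{proof}
Data with the first property exist: lift the $y_k$ to a resolution of $\CX$. Choose such data with $\dim S$ minimal, over all subsequences. If a nonzero holomorphic germ $\phi$ violated the second property, then $|\phi(s_k)|\le r^c$ along a subsequence, with $c>0$. By the {\L}ojasiewicz inequality, $s_k$ would lie within $r^{c'}$ of $\{\phi=0\}$. Lifting the nearest points to a resolution of this hypersurface would lower $\dim S$.
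\end{proof}

Put $t(s)=\pi(x(s))$. ``General $s$'' means $s$ outside a proper analytic subgerm. In particular $s_k$ is general.

\subsection{The cones}
Given holomorphic germs $g=(g_1,\dots,g_n)$ on $S\times\CX$, define a holomorphic germ $J$ by $(dg_1\wedge\dots\wedge dg_n)^{\otimes l}=J\eta$, where the differentials are taken along the fibres of $\pi$. Up to a normalizing constant, which we ignore, $\mu=|J|^{-2/l}g^*dV$.

\begin{lem}\label{kollar}
There are germs $g_1,\dots,g_n,\zeta$ on $(S\times\CX,(0,o))$, coprime positive integers $e,e'$, an integer $q$ and a rational number $\beta>0$ such that the following hold for general $s$.
\begin{enumerate}
\item The map $g:(X_{t(s)},x(s))\to(\BC^n,0)$ is finite of degree $q$. On this germ, $\zeta=O(|g|^{e'/e})$ and $J=O(|g|^{l(n-\beta)})$.
\item There are an irreducible hypersurface $C_s\subset\BC^n\times\BC$, invariant under $\lambda\cdot(z,\zeta)=(\lambda^ez,\lambda^{e'}\zeta)$, and a nonzero homogeneous rational function $J_0$ on $C_s$, with the following property. Over a general $z$ the cone $C_s$ has $q$ distinct points. The values of $(\zeta,J_0)$ at these points are the limits, as $\lambda\to0$, of the values of $(\lambda^{-e'}\zeta,\lambda^{-el(n-\beta)}J)$ on $g^{-1}(\lambda^ez)$.
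\item The measure $\mu_C=|J_0|^{-2/l}dV(z)$ has finite mass on $C_s\cap\{1<|z|<2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
We carry out the construction of a Koll\'ar component \cite{Xu} with the parameter $s$. Let $Z=S\times_\BD\CX$, let $\Delta_Z$ be the pull-back of $\Delta$, and let $\Sigma\subset Z$ be the graph of $x$. The space $Z$ is normal, being flat over $S$ with normal fibres. Near $(0,o)$ we have $K_Z+\Delta_Z\sim_\BQ0$.

\step{Step 1: A divisor.} Take a log resolution $\rho:Y\to Z$ of $\Delta_Z$ and of the ideal of $\Sigma$, obtained by blow-ups. Write $K_Y+\sum(1-A_i)E_i=\rho^*(K_Z+\Delta_Z)$. Let $I=\{i:\rho(E_i)\supset\Sigma\}$ and $Z^\circ=Z\setminus\bigcup_{i\notin I}\rho(E_i)$. For general $s$, $\rho$ restricts to a log resolution of the klt fibre. Hence $A_i>0$ for $i\in I$.

Perturb the divisor of the ideal of $\Sigma$ to a generic effective $\BQ$-divisor $G=\sum b_iE_i$ with $-G$ relatively ample. After scaling $G$, we have $b_i\le A_i$ for all $i\in I$, with equality for exactly one divisor $E$. If the perturbation is small, $\rho(E)=\Sigma$. Let $A$ be the log discrepancy of $E$. Apply (T5b) over $Z^\circ$ to $\sum(1-A_i+b_i)E_i$. It shows that the general fibre $E_s$ of $E\to S$ is connected. This fibre is smooth, hence irreducible.

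\step{Step 2: Finite generation.} Let $\fa_j=\rho_*\CO_Y(-jE)$. Take a general effective $H\sim_\BQ-G$ with small coefficients, and put
\[
\Gamma=H+\sum_{i\in I,\ E_i\ne E}\max\{1-A_i+b_i,0\}\,E_i .
\]
Over $Z^\circ$ we have $K_Y+\Gamma\sim_\BQ E'-E$, where $E'$ is effective, exceptional and does not contain $E$. By (T5a) there is $e$ such that $\fa_{je}=\fa_e^j$ on $Z^\circ$ for all $j$. So over $Z^\circ$ the blow-up of $\fa_e$ is normal and has a single exceptional divisor $\bar E$, which is birational to $E$.

Let $g_1,\dots,g_n$ be general linear combinations of generators of $\fa_e$. For general $s$ they have no common zero on the $(n-1)$-dimensional variety $\bar E_s$. They therefore define a finite map $\bar E_s\to\BP^{n-1}$, and $|g|$ is comparable to $|\fa_e|$ near $x(s)$. Every function of order $j$ along $E$ is then $O(|g|^{j/e})$, since its $e$-th power lies in $\fa_e^j$. The form $dg_1\wedge\dots\wedge dg_n$ has order $ne-1$ along $E$, so $\ord_EJ=l(ne-A)$. We put $\beta=A/e$.

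\step{Step 3: The cone.} Choose $\zeta_0$ with $\ord_E\zeta_0\equiv1\pmod e$. Put $\zeta=\zeta_0h$ for a general $h\in\fa_e$, and $e'=\ord_E\zeta$. This gives (i).

The leading terms of $g,\zeta,J$ along $E_s$ are homogeneous functions on its normal bundle $\mathcal N_s$. Since $\bar E$ is the only exceptional divisor, the rescaled fibres $g^{-1}(\lambda^ez)$ converge, for general $z$, to the fibre of $\mathcal N_s\to\BC^n$ over $z$. That fibre is a union of orbits of the $e$-th roots of unity. The leading term of $\zeta$ separates the points of one orbit, because $e'\equiv1\pmod e$. It separates different orbits, because $\fa_e$ embeds $\bar E_s$ and $h$ is general. So $\mathcal N_s$ maps birationally to an irreducible hypersurface $C_s$, and (ii) follows.

Finally, for $j$ sufficiently divisible, $\CO_Y(-jeG)$ is generated by functions in $\fa_{jeA}=\fa_e^{jA}$. If $z_i$ are local equations of the $E_i$, we get $\prod|z_i|^{b_i}\le C_s'|g|^\beta$, with a constant $C_s'$ depending on $s$. Near $E_s$, the measure $|g|^{-2\beta}|\eta\wedge\bar\eta|^{1/l}$ is thus dominated by a multiple of $\prod|z_i|^{2(A_i-b_i-1)}dV$. As $A_i>b_i$ for $E_i\ne E$, its residue along $E_s$ has finite mass. This is (iii).
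\end{proof}

\subsection{Comparison with the fibres}
We now write $g=g(s_k,\cdot)$, $C_k=C_{s_k}$ and $\sigma=-\log|z|$. For a homogeneous $D\in\kappa[z]$ we put $\|D\|=|D(s_k,z)|/|z|^{\deg D}$.

\begin{lem}\label{approx}
\begin{enumerate}
\item There are open sets $W\subset X_{t_k}$ on which $g$ is a branched covering of degree $q$ of a ball of radius $r^{o(1)}$ centered at $0$. For each fixed $a>0$, $W$ contains $B(y_k,r^a)$, and $W\cap\{|g|<r^a\}$ lies in $B(y_k,r^{a'})$ for some $a'>0$. If $|z-g(y_k)|\le r^{3q}$, then $z\in g(B(y_k,r^2))$.
\item The cones $C_s$ and the functions $J_0$ are defined over $\kappa$. There is a nonzero homogeneous $D\in\kappa[z]$ such that, over $\{D\ne0\}$, $C_s\to\BC^n$ is unramified and $\zeta,J_0$ are units.
\item There are $c_1\in(0,c_0/10)$ and $\vep_0>0$ with the following property. Put $\Lambda=c_1L$. For each fixed $a\in(0,c_1]$, the coverings $W$ and $C_k$ are isomorphic over
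\[
\CA(a)=\{z:\ aL<\sigma<10\Lambda,\ \|D\|>r^{\vep_0a}\}.
\]
These isomorphisms are compatible, and under them $\mu/\mu_C\to1$ uniformly.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The zero set of $(\pi-t(s),g)$ in $S\times\CX$ has the form $\Sigma\cup Z'$, with $\Sigma\not\subset Z'$. Choose a germ $\tilde\phi$ vanishing on $Z'$ such that $\phi(s)=\tilde\phi(s,x(s))$ is not identically zero and vanishes at the $s$ excluded in Lemma~\ref{kollar}. By the Nullstellensatz, for some $M$ and a small $\vep$,
\[
\big(|\phi(s)|\,|y-x(s)|\big)^M\le C\big(|\pi(y)-t(s)|+|g(s,y)|\big)\quad\text{whenever }|y-x(s)|\le\vep|\phi(s)|.
\]
Put $\delta(s)=\vep'|\phi(s)|^{2M}$ with $\vep'$ small. Inside these balls, $(s,\pi-t(s),g)$ is proper over $\{(s,t,z):|t|,|z|<\delta(s)\}$. It is a branched covering, and its degree is $q$ because $X_{t(s)}$ is reduced. Let $W$ be its slice at $s=s_k$, $\pi=t_k$. We have $\delta(s_k)=r^{o(1)}$ and $|t_k-t(s_k)|\le Cr^{c_0}$, and the two inclusions follow.

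For a linear form $\ell$ of norm one, $\prod_{g(y)=z}\ell(y-y_k)$ is a bounded holomorphic function of $z$ which vanishes at $g(y_k)$. The Schwarz lemma and a suitable choice of $\ell$ give $\prod_{g(y)=z}|y-y_k|\le r^{o(1)}|z-g(y_k)|$. This proves the last claim of (i).

(ii) Let $y^1,\dots,y^q$ be the points over $(s,t,z)$, and put
\[
P(T)=\prod_i\big(T-\zeta(y^i)\big),\qquad Q(T)=\sum_iJ(y^i)\prod_{j\ne i}\big(T-\zeta(y^j)\big).
\]
Then $JP'(\zeta)=Q(\zeta)$. Give $z,\zeta,J$ the weights $e,e',el(n-\beta)$. A coefficient $F$ of $P$ or $Q$ of weight $j$ is bounded and holomorphic, and $F(s,0,z)=O(|z|^{j/e})$. Let $F_0$ be the homogeneous part of degree $j/e$ of $F(s,0,\cdot)$; it is zero unless $e$ divides $j$. By Cauchy's estimates, the coefficients of $F_0$ are bounded by a power of $|\phi|^{-1}$. So they lie in $\kappa$.

Let $P_0,Q_0$ be the polynomials with coefficients $F_0$. By Lemma~\ref{kollar}(ii), $C_s=\{P_0=0\}$ and $J_0=Q_0/P_0'$. Take for $D$ the product of $P_0(0)$, the discriminant of $P_0$, and the resultant of $P_0$ and $Q_0$.

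(iii) At $(s_k,t_k-t(s_k))$, Cauchy's estimates give $|F-F_0|\le r^{o(1)}(|z|^{(j+1)/e}+r^{c_0})$. If $c_1$ is small, the first term dominates when $\sigma<10\Lambda$. Take $z\in\CA(a)$ and rescale to $|z|=1$. The coefficients of $P,Q$ then differ from those of $P_0,Q_0$ by at most $r^{a/e+o(1)}$.

The roots of $P_0$ are bounded by $r^{o(1)}$. Their mutual distances, and the moduli of $Q_0$ at them, are at least $r^{\vep_0a+o(1)}$. Take $\vep_0=1/(4eq)$. By Rouch\'e's theorem, exactly one root of $P$ lies within $r^{2\vep_0a}$ of each root of $P_0$. Matching the roots identifies the coverings, and $J/J_0\to1$.
\end{proof}

\section{Uniform estimates on the bases of the cones}

\subsection{A toroidal model}
Let $B_0$ be a projective variety whose function field is the subfield of $\kappa$ generated by the coefficients of $P_0,Q_0$. The points $s_k$ determine points $b_k\in B_0$. By Lemma~\ref{vertex}, on any birational model the distance from $b_k$ to a given proper subvariety is $r^{o(1)}$.

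Over a Zariski open subset of $B_0$, the group $\BC^*$ acts freely on $\{P_0=0,\ D\ne0\}$. Let $\CE_0$ be a smooth projective compactification of the quotient on which the map to $B_0\times\BP^{n-1}$ is regular. This map is generically finite. By Kodaira's lemma, the pull-back of a product polarization is the sum of an ample and an effective $\BQ$-divisor. Apply (T6), with $Z_0$ containing this effective divisor and the complement of the quotient.

We obtain a toroidal morphism $\CE\to B$ with boundary $\sum D_i$. Put $U=\CE\setminus\bigcup D_i$, and let $U_k\subset\CE_k$ be the fibres over $b_k$. They are smooth, and connected because $C_k$ is irreducible. A dense open subset of $C_k$ is a $\BC^*$-bundle over $U_k$.

Let $\psi_i\le0$ be the logarithm of the squared norm of the canonical section of $\CO(D_i)$. The morphism $\CE\to\CE_0$ has an effective relatively anti-ample exceptional divisor, and it lies in the boundary. So, for suitable metrics, there are $\gamma_i>0$ and a K\"ahler form $\om_\CE$ on $\CE$ with
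\begin{equation}\label{kodaira}
\ddc\Big(\log|z|^2+\sum\gamma_i\psi_i\Big)\ge\om_\CE\quad\text{on }U_k .
\end{equation}

Give $U_k$ the metric $\olog=\om_\CE+\sum\grad{\psi_i}$, with distance $d_{\log}$. In the logarithms of toroidal coordinates, $\olog$ is comparable to the Euclidean metric and the fibres are affine subspaces. Hence every $w\in U_k$ is the center of a holomorphic \emph{chart} $\BB(0,4)\hookrightarrow U_k$ in which $\olog$ is uniformly comparable to the Euclidean metric. Let $V(w)$ be the image of the closed unit ball.

Write $|z|^{-2\beta}\mu_C$ as the product of a measure $\nu$ on $U_k$ and Haar measure on the orbits. The function $\|D\|$, and the densities of $\nu$ and $(\ddc\log|z|)^{n-1}$ with respect to $\olog^{n-1}$, are powers of norms of rational sections of line bundles on $\CE$. These sections have no zeros or poles in $U$. Therefore:
\begin{equation}\label{mono}
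\text{the logarithm of each is a linear combination of the $\psi_i$ plus a smooth function on $\CE$.}
\end{equation}
In particular $\log\|D\|$ is uniformly $d_{\log}$-Lipschitz, and $\nu$ is comparable to $\exp(\sum a_i\psi_i)\,\olog^{n-1}$ for some $a_i$. If $D_i$ dominates $B$, then $a_i>0$ by Lemma~\ref{kollar}(iii). Otherwise $\psi_i=o(L)$ uniformly on $\CE_k$.

We call a sequence of points or subsets of $U_k$ \emph{moderate} if all the $\psi_i$ are uniformly $o(L)$ on it.

\begin{lem}\label{moderate}
\begin{enumerate}
\item There is a torus $\BT=\{|z_j|=\rho_j,\ 1\le j\le n\}$ in the unit sphere, with all $\rho_j>0$, such that the points of $\CE_k$ over $\BT$ form a moderate set.
\item Two moderate points are at distance $d_{\log}=o(L)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Choose a nonzero homogeneous $D'\in\BC(B)[z]$ vanishing on the images of those $D_i$ that dominate $B$. Then $\|D'\|^2\le r^{o(1)}\exp(\sum\psi_i)$ on $\CE_k$. Divide $D'(b_k,\cdot)$ by its largest coefficient, which has size $r^{o(1)}$. A subsequence converges to a nonzero polynomial. Take for $\BT$ a torus on which one monomial of the limit dominates the sum of the others.

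(ii) Let $U'$ be the part of $U$ over a Zariski open set where the fibres are connected. Let $\delta$ be the distance to $\CE\setminus U'$ in a real algebraic embedding. Consider the supremum of the $\vep'$ such that any two points of one fibre in $\{\delta\ge\vep\}$ can be joined, within that fibre, in $\{\delta\ge\vep'\}$. It is positive by compactness, because $U'\to B$ is a submersion. It is semialgebraic in $\vep$ by Hardt's triviality theorem \cite[\S9.3]{BCR}. So it exceeds $\vep^M$ for some $M$ and all small $\vep$.

By the same theorem, the joining paths can be taken semialgebraic of bounded complexity. Such a path splits into boundedly many arcs on which the moduli and arguments of algebraic coordinates adapted to the boundary are monotone. Its $\olog$-length is therefore at most $C\log(1/\vep)$. For moderate points we can take $\vep=r^{o(1)}$.
\end{proof}

\subsection{A Harnack inequality}

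\begin{lem}\label{harnack}
For every bounded $\om_\CE$-psh function $v$ on $\CE_k$ and all $w,w'\in U_k$,
\[
\sup_{V(w')}v\le\sup_{V(w)}v+C\big(1+d_{\log}(w,w')\big).
\]
\end{lem}

\begin{proof}
By decreasing approximation we may assume that $v$ is smooth. The K\"ahler form $\om_w=C\om_\CE+\ddc\sum\log(1+e^{\psi_i-\psi_i(w)})$ dominates $\olog/C$ on the chart centered at $w$. Let $a(w)$ be a median of $v$ on this chart, and let $v_T$ be $v-a(w)$ truncated at $\pm T$. Then
\[
\int_{\CE_k}\grad{v_T}\wedge\om_w^{n-2}=-\int_{\CE_k}v_T\,\ddc v\wedge\om_w^{n-2}\le2T\int_{\CE_k}\om_\CE\wedge\om_w^{n-2}\le CT.
\]
By the Poincar\'e inequality, $\{|v-a(w)|\ge T\}$ has measure at most $C/T$ in the chart. So $|v-a(w)|^{1/2}$ has bounded integral there. The $L^{1/2}$ mean value inequality for nonnegative subharmonic functions now gives $|\sup_{V(w)}v-a(w)|\le C$. Charts with nearby centers overlap in a set whose measure is bounded below, so their medians differ by at most $C$. Sum these bounds along a path.
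\end{proof}

\subsection{Localization of the measure}
The measure $\nu$ may be spread over a region of unbounded diameter. A small quasi-psh weight confines it.

\begin{lem}\label{local}
There are a constant $R_1$, moderate points $w_k$, smooth functions $\theta$ and $0\le\chi_1\le1$, and a function $0\le H_1\le C$ on $U_k$, such that
\begin{enumerate}
\item $\Xi:=\ddc(\beta\log|z|+\theta)\ge0$ and $\grad{\chi_1}\le H_1\Xi$;
\item $\theta\le C^{-1}\sum\psi_i+o(L)$ on $U_k$, and $\theta=o(L)$ at moderate points;
\item $\chi_1$ and $H_1$ vanish outside the ball $B_k=\{d_{\log}(\cdot,w_k)<R_1\}$, which has bounded volume;
\item $e^{-\theta}\nu\le C\olog^{n-1}$, $\ \int\chi_1^2e^{-\theta}d\nu=1$ and $\int H_1e^{-\theta}d\nu\le\frac1{100}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $0<\delta'\ll\delta\ll\beta$ such that $a_i'=a_i-\delta\gamma_i-\delta'$ is positive whenever $D_i$ dominates $B$. Then $\sum a_i'\psi_i$ attains its maximum on $U_k$ at a point $w_k$. Comparison with a point over $\BT$ shows that $w_k$ is moderate. Put
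\[
x_i=\psi_i-\psi_i(w_k),\qquad \varrho=\sum\jb{x_i},\qquad \theta=\delta\sum\gamma_i\psi_i+\delta'\sum\big(x_i+\jb{x_i}\big).
\]
Since $x_i\le o(L)$, property (ii) holds.

The function $x+\jb x$ has derivative in $(0,2)$ and second derivative $\jb x^{-3}$. Hence
\[
C\om_\CE+\ddc\sum\big(x_i+\jb{x_i}\big)\ge\varrho^{-3}\olog .
\]
With \eqref{kodaira}, this gives $\Xi\ge\delta'\varrho^{-3}\olog$. The form on the left has a bounded potential on $\CE_k$, so its total volume is that of $C\om_\CE$. It follows that $\{\varrho\le R\}$ has $\olog$-volume at most $CR^{3n}$.

By the choice of $w_k$, after adding a constant $o(L)$ to $\theta$ we have
\[
e^{-\theta}\nu\le Ce^{-\delta'\varrho}\olog^{n-1}\ \text{ on }U_k,\qquad e^{-\theta}\nu\ge\olog^{n-1}\ \text{ on }V(w_k).
\]
Let $O$ be the component of $\{\varrho<R+2\}$ containing $w_k$. Since $\varrho$ is uniformly Lipschitz, the volume bound and a packing argument bound the diameter of $O$ in terms of $R$.

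Fix a smooth function $0\le\chi_0\le1$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
\chi_1=\mathbf 1_O\,\chi_0(\varrho-R),\qquad H_1=CR^3\,\mathbf 1_{O\cap\{R\le\varrho\le R+1\}}.
\]
Then (i) and (iii) hold, and $\int H_1e^{-\theta}d\nu\le CR^{3n+3}e^{-\delta'R}$. For large $R$ we have $\chi_1=1$ on $V(w_k)$. Fixing $R$ large and adding a bounded constant to $\theta$ gives (iv).
\end{proof}

\section{Uniform H\"older estimate}

For a suitable constant $C$, the function $u=\vph+C|y-y_k|^2$ is psh and uniformly bounded on $W$. Put
\[
W(\sigma)=W\cap\{|g|<e^{-\sigma}\},\qquad M(\sigma)=\sup_{W(\sigma)}u .
\]
We identify $W$ with $C_k$ over the sets $\CA(a)$, so that $z=g$.

\begin{prop}\label{key}
There is $c_2>0$ such that $M(5\Lambda)-M(7\Lambda)\le r^{c_2}$ along a subsequence.
\end{prop}

\begin{proof}
Suppose instead that $M(5\Lambda)-M(7\Lambda)=r^{o(1)}$.

\step{Step 1: Control by a single chart.} Consider the $w\in U_k$ with $\|D\|>e^{-\vep_0\Lambda}$. For $\Lambda<\sigma<10\Lambda$, let $\hat u(w,\sigma)$ be the maximum of $\max\{u,M(7\Lambda)\}$ on the circle $|z|=e^{-\sigma}$ in the orbit over $w$. It equals $M(7\Lambda)$ for $\sigma>7\Lambda$, and we extend it by this constant. Then $\hat u$ is psh on this part of the cone, and it is convex and nonincreasing in $\sigma$.

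For $h>M(7\Lambda)$, write $\{\hat u<h\}=\{\sigma>v_h(w)\}$, where $\Lambda\le v_h\le7\Lambda$. This Hartogs domain is locally pseudoconvex, so $v_h+\log|z|$ is psh. The function
\[
\max\{v_h+8\vep_0^{-1}\log\|D\|,\ 0\}
\]
vanishes near $\{\|D\|=e^{-\vep_0\Lambda}\}$. It therefore extends to a bounded $C\om_\CE$-psh function on $\CE_k$. At moderate points it equals its first entry. Lemma~\ref{harnack} and the Lipschitz bound on $\log\|D\|$ give, for moderate $w$,
\[
v_h(w)\le\sup_{V(w_k)}v_h+C\big(1+d_{\log}(w,w_k)\big).
\]
Put $M_0(\sigma)=\sup_{w\in V(w_k)}\hat u(w,\sigma)$. This function is convex and nonincreasing. Letting $h$ decrease to $M_0(\sigma)$, we obtain
\begin{equation}\label{shift}
\hat u\big(w,\ \sigma+C(1+d_{\log}(w,w_k))\big)\le M_0(\sigma)\qquad\text{for moderate $w$ and }\sigma>\Lambda .
\end{equation}

By \eqref{shift} and Lemma~\ref{moderate}, $g_\vee u\le M_0(4\Lambda)$ on the torus $e^{-9\Lambda/2}\BT$. The maximum principle on the corresponding polydisc gives $M(5\Lambda)\le M_0(4\Lambda)$. Also $M_0(7\Lambda)=M(7\Lambda)$. By convexity, the slope $\tau=-M_0'$ satisfies
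\[
r^{o(1)}\le\tau\le C/\Lambda\quad\text{on }[2\Lambda,4\Lambda].
\]

\step{Step 2: A scale at which $u$ is almost homogeneous.} The monotone function $\log\tau$ varies by $o(\Lambda)$ on $[2\Lambda,4\Lambda]$. So there are subintervals, with lengths tending to infinity, on which its variation tends to $0$. Let $\sigma_k$ be their midpoints, and put
\[
\tau_k=\tau(\sigma_k),\qquad \xi=\log|z|+\sigma_k,\qquad u_k=\frac{u-M_0(\sigma_k)}{\tau_k}.
\]
Then $(M_0(\sigma_k-\xi)-M_0(\sigma_k))/\tau_k\to\xi$ locally uniformly.

Cover $B_k$ by boundedly many charts, linked to the chart at $w_k$ by overlaps whose measure is bounded below. Over each chart choose a fibre coordinate $\lambda\in\BC^*$ for which $\xi-e\log|\lambda|$ is bounded in $C^1$. We may assume that these functions of $w$ converge uniformly. By \eqref{shift}, $u_k\le\xi+C+o(1)$ locally uniformly. Since $M_0(\sigma_k)>M(7\Lambda)$, the supremum of $u_k$ on $\{w\in V(w_k),\ \xi=0\}$ is $0$.

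By compactness of psh functions, applied successively along the overlaps, $u_k$ subconverges in $L^1_{\rm loc}$ over each chart to a psh function $u_\infty\le\xi+C$. On each fibre $\BC^*$, the function $u_\infty-\xi$ is subharmonic and bounded above, hence constant. Thus $u_\infty=\xi+v(w)$ with $v$ quasi-psh.

As $\vep\to0$, $e^{-2\vep v}\to1$ in $L^1$ on compact subsets of the chart. By (T4), for any $\delta>0$ we can fix $\vep\in(0,\beta/4)$ such that
\begin{equation}\label{homog}
\limsup_k\int_{w\in B_k}\phi(\xi)\,\big|e^{-2\vep(u_k-\xi)}-1\big|\ \olog^{n-1}\,d{\rm Haar}\le\delta\int\phi(\xi)\,d\xi
\end{equation}
for every bounded $\phi\ge0$ with compact support. Here Haar measure is normalized to project to $d\xi$.

\step{Step 3: An almost holomorphic cutoff.} Put $m=2\vep/\tau_k$. Then $m=r^{o(1)}$ and $m\to\infty$. Define
\[
\Theta_0=\theta+\Theta_{\rm rad},\qquad \Theta_{\rm rad}=2\beta\log|z|-2\vep\xi+\vep\jb\xi,\qquad \chi=\chi_1(w)\,\chi_0(|\xi|-T).
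\]
The function $\Theta_{\rm rad}-\beta\log|z|$ is convex and increasing in $\xi$. Hence $\ddc\Theta_0\ge\Xi+\vep\jb\xi^{-3}\grad\xi$, and $\grad\chi\le H\,\ddc\Theta_0$ with
\[
H=2\chi_0(|\xi|-T)^2H_1+C\vep^{-1}T^3\chi_1^2\,\mathbf 1_{\{T\le|\xi|\le T+1\}} .
\]
By Lemma~\ref{approx}(iii), on $\{w\in B_k,\ |\xi|\le T+1\}$ the measure $e^{-mu-\Theta_0}\mu$ is a constant multiple of
\[
(1+o(1))\,e^{-2\vep(u_k-\xi)}\,e^{-\vep\jb\xi}\,e^{-\theta}\,d\nu\,d{\rm Haar}.
\]
We now use Lemma~\ref{local}(iv) and \eqref{homog}. For large $k$, the quotient of the integrals of $H$ and $\chi^2$ against this measure is at most $\frac1{50}+C\delta+C\vep^{-1}T^3e^{-\vep T}$. Choose $\delta$ small, which fixes $\vep$, and then choose $T$ large. We get
\begin{equation}\label{rayleigh}
\int He^{-mu-\Theta_0}d\mu\le\frac14\int\chi^2e^{-mu-\Theta_0}d\mu .
\end{equation}

\step{Step 4: Extension of the weight.} Fix $a\in(0,c_1)$ with $4na<\vep c_1$. By Lemma~\ref{local}(ii) and \eqref{mono}, there is $a'>0$ such that $\theta<-a'L$ wherever $\|D\|\le2r^{\vep_0a}$. Also $\theta\to-\infty$ at the boundary of $U_k$. So $\theta'=\max\{\theta,-a'L\}$ extends by the constant $-a'L$ to $W\cap\{aL<\sigma<10\Lambda\}$, and $\theta'+\Theta_{\rm rad}$ is psh there.

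Let $\Theta$ be the maximum of $\theta'+\Theta_{\rm rad}$ and the value of $\Theta_{\rm rad}$ at $\sigma=6\Lambda$. Since $\theta'\le o(L)$, the function $\Theta$ is constant for $\sigma>7\Lambda$. It thus extends to a bounded psh function on $W(aL)$. Near the supports of $\chi$ and $H$ it equals $\Theta_0$.

The function $\Theta_{\rm rad}$ increases with $|z|$ and equals $-\vep\sigma_k+O(1)$ at $|z|=1$. Together with Lemma~\ref{local}, this gives
\begin{equation}\label{gain}
\sup_{W(aL)}\Theta\le-2\vep\Lambda+o(L),\qquad \int_{\supp\chi}e^{-\Theta}d\mu\le C .
\end{equation}

\step{Step 5: Conclusion.} Let $\|\cdot\|$ be the norm of $L^2(W(aL),e^{-mu-\Theta}\mu)$. By (T2) and \eqref{rayleigh}, some holomorphic $F$ on $W(aL)$ satisfies $\|F-\chi\|\le\frac12\|\chi\|$. Hence $F\not\equiv0$ and
\begin{equation}\label{conc}
\|F\|^2\le9\int_{\supp\chi}|F|^2e^{-mu-\Theta}d\mu .
\end{equation}
Let $y\in\supp\chi$. This point lies in $X_{t_k}^\circ$, because $g$ is unramified and $J\ne0$ there. By Lemma~\ref{approx}(i), $B(y,r^{2a})\subset W(aL)$, and $m|u-\vph|\le1$ on $W(aL)$. As $m=r^{o(1)}$, Proposition~\ref{BM} applies with $R=r^{2a}$. It gives
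\[
|F(y)|^2e^{-mu(y)}\le Cr^{-4na}e^{\sup\Theta}\|F\|^2 .
\]
Inserting this in \eqref{conc} and using \eqref{gain}, we find $1\le r^{2\vep c_1-4na+o(1)}$. This contradicts the choice of $a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
The first estimate is Theorem~\ref{B}. It remains to contradict \eqref{fail}.

The function $u'=r^{-c_2}(u-M(5\Lambda))$ is psh and nonpositive on $W(5\Lambda)$. By Proposition~\ref{key} and the maximum principle, $u'\ge-1$ at a point lying over some $z_0\in e^{-6\Lambda}\BT$. By Lemma~\ref{moderate}, this point is joined to every other point over $z_0$ by a chain of $o(L)$ sets, each the product of a moderate chart and an annulus $\{|\sigma-6\Lambda|<C\}$.

For a nonpositive psh function on such a set, the $L^1$ norm on a fixed compact part is at most $C$ times its absolute value at any point of that part. So the $L^1$ norm of $u'$ at the end of each chain is at most $C^{o(L)}=r^{o(1)}$. By \eqref{mono}, $\olog$ and $\ddc\log|z|$ are comparable up to factors $r^{o(1)}$ at moderate points. Hence the mean of $\Psi=g_*u'$ over a ball of radius $r^{o(1)}|z_0|\le|z_0|$ about $z_0$ is at least $-r^{o(1)}$.

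We have $|g(y_k)|\le Cr^{c_0}\le e^{-7\Lambda}$. The supremum of $\Psi$ on the ball of radius $R$ about $g(y_k)$ is convex in $\log R$. It is nonpositive at $R=\frac12e^{-5\Lambda}$ and at least $-r^{o(1)}$ at $R=3e^{-6\Lambda}$. By convexity it is at least $-r^{o(1)}$ at $R=r^{3q}$ as well. Since $u'\ge\Psi\circ g$, Lemma~\ref{approx}(i) gives
\[
\sup_{B(y_k,r^2)}u\ge M(5\Lambda)-r^{c_2+o(1)} .
\]
On the other hand $B(y_k,r)\subset W(5\Lambda)$, and $|u-\vph|\le Cr^2$ on this ball. So the left side of \eqref{fail} is at most $r^{c_2+o(1)}+Cr^2$, a contradiction.
\end{proof}

\section{Families of Calabi--Yau varieties}

\begin{proof}[Proof of Corollary~\ref{C}]
(i) Assumption (KLT) holds with $\Delta=0$. Write $i^{n^2}\Omega_t\wedge\overline\Omega_t=f_t\om_t^n$. For some $p>1$, the norms $\|f_t\|_{L^p}$ are locally bounded in $t$ by \cite[Lemma 4.4]{DGG}; see also \cite[\S6]{Pan}. The function $f_t$ is positive and jointly continuous wherever $\pi$ is a submersion, which gives the lower bound in (IB). Theorem~\ref{A} applies.

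(ii) The potential is a bounded solution of $(\om+\ddc\vph)^n=e^{\lambda\vph}\mu$, where $\lambda\in\mathbb R$ and $\mu$ is an adapted measure of the pair. The density of $\mu$ lies in $L^p$ for some $p>1$ \cite[\S6]{EGZ}. Apply Theorem~\ref{A} to the constant family.
\end{proof}

\end{document}
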